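\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1(\F)}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Er}{E_{\mathrm{ran}}}
\newcommand{\Ea}{E_{\mathrm{adv}}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ev}{ev}

\title{How many random errors can a Reed--Solomon decoder correct?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Reed--Solomon codes can be decoded from random errors up to capacity in nearly linear time, over every finite field and for every set of evaluation points. More generally, a code of length $n$ and dimension $k$ can be decoded from $e$ random and $e'$ adversarial errors whenever $e+2e'\le n-k-\eps n$, which is optimal up to the term $\eps n$. We attach to the received word a point of the type $A$ Weyl chamber, which takes a bounded step each time a symbol is read. As in the reflected walk of $p$-adic singular numbers, the gaps between its coordinates carry a flag, and a fresh random step is in general position with respect to this flag. The decoder sifts out the random errors by collecting symbols which are in special position.
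\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Preface}
Since its early days, coding theory has distinguished three ways in which a symbol may be damaged:
\begin{enumerate}
\item[(I)] it is erased, and the receiver knows this,
\item[(II)] it is silently replaced by a random symbol, or
\item[(III)] it is silently replaced by a symbol chosen by an adversary.
\end{enumerate}
For a Reed--Solomon code, damage of type (I) uses up one redundant symbol and damage of type (III) uses up two, and classical algorithms achieve this. A decoder with unlimited time pays only about one symbol for type (II). It is an old question whether an efficient decoder can do the same.

Our main result, Theorem \ref{thm:main}, says that it can, over every finite field. The proof borrows a mechanism from $p$-adic random matrix theory, the one behind the reflected walk of Van Peski \cite{VP}.

\subsection{Decoding Reed--Solomon codes}
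Let $\F=\F_q$ and let $\alpha_1,\ldots,\alpha_n\in\F$ be distinct. The Reed--Solomon code of dimension $k$ and rate $R=k/n$ consists of the vectors $(f(\alpha_1),\ldots,f(\alpha_n))$ with $f\in\F[X]$ of degree less than $k$. Classical decoders correct a fraction $(1-R)/2$ of errors. The interpolation method of Sudan \cite{Sudan} and Guruswami--Sudan \cite{GS} lists all codewords within the Johnson radius $1-\sqrt R$. When the errors are random, the transmitted word is determined with high probability up to a fraction $1-R-\eps$, see Rudra--Uurtamo \cite{RU}. Finding it beyond the Johnson radius seemed hard enough to serve as a cryptographic assumption, see Kiayias--Yung \cite{KY}.

Much of the progress came from changing the code. Bleichenbacher--Kiayias--Yung \cite{BKY} and Coppersmith--Sudan \cite{CS} treated random errors in interleaved codes, and Guruswami--Rudra \cite{GR} and Kopparty \cite{Kop} reached capacity with folded and multiplicity codes. Brakensiek--Chen--Putterman--Zhang \cite{BCPZ} studied mixtures of (II) and (III), which they call semi-adversarial errors, and gave fast decoders for such variants.

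In 2026, Brakensiek--Chen--Putterman--Zhang--Zheng \cite{BCPZZ} passed the Johnson radius for ordinary Reed--Solomon codes of low rate, with worst-case errors, and Jeronimo \cite{Jer} reached capacity at all rates.\footnote{These two preprints are described from memory, and there may be later improvements which we have missed. No result from them is used in our proofs.} They interpolate a polynomial relation between $f$ and its derivatives, although the derivatives are never transmitted, and then solve this differential equation. The last step requires large characteristic, so it excludes the binary fields over which these codes are most often used. The exponent in the running time also grows as capacity is approached.

\subsection{Random errors are as cheap as erasures}

\begin{defi}\label{def:noise}
Let $f\in\F[X]$ have degree less than $k$, and let $\Er,\Ea\subset\{1,\ldots,n\}$ be disjoint. A random word $w\in\F^n$ is a \emph{$\delta$-corruption of $f$ on $(\Er,\Ea)$} if its coordinates are independent, $w_i=f(\alpha_i)$ for $i\notin \Er\cup\Ea$, and
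\[
\Pr(w_i=z)\le\delta\qquad\text{for all } i\in\Er,\ z\in\F .
\]
The values on $\Ea$ are unrestricted, and in particular may be any fixed symbols.
\end{defi}

\begin{thm}\label{thm:main}
For every $\eps\in(0,1)$ there are constants $c,C>0$ and a deterministic algorithm with the following property. Let $\F$ be any finite field, let $n\ge C$ and $k\geq 1$, and let $\alpha_1,\ldots,\alpha_n\in\F$ be distinct. Let $w$ be a $\delta$-corruption of $f$ on $(\Er,\Ea)$, where
\begin{equation}\label{eq:budget}
|\Er|+2|\Ea|\le n-k-\eps n .
\end{equation}
Given only $k$, the $\alpha_i$ and $w$, the algorithm outputs $f$ with probability at least $1-(C\delta)^{cn}$. It always uses at most $Cn(\log n)^{O(1)}$ field operations, where the exponent is an absolute constant.
\end{thm}

The bound \eqref{eq:budget} cannot be raised above $n-k$. Indeed, uniform symbols carry no more information than erasures, and there are two codewords which differ in only $n-k+1$ places.

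The $q$-ary symmetric channel replaces each symbol independently, with probability $\theta$, by a uniformly chosen different symbol. Since $q\ge n$, its capacity tends to $1-\theta$ as $n\to\infty$.

\begin{cor}\label{cor:capacity}
Fix $\theta,\eps\in(0,1)$. Every Reed--Solomon code of length $n$ and rate at most $1-\theta-2\eps$ can be decoded on the $q$-ary symmetric channel with $n(\log n)^{O(1)}$ field operations and error probability $e^{-\Omega(n)}$.
\end{cor}

We know of no earlier decoder for general Reed--Solomon codes which reaches capacity in polynomial time in bounded characteristic, or in nearly linear time in any characteristic.

\subsection{Interpolation as a reflected walk}
Van Peski \cite[Theorem 1.2]{VP} showed that the singular numbers of a product of minimal isotropic $p$-adic steps perform a walk with jump rates $t,t^2,\ldots,t^N$, where $t=1/p$, reflected at the walls of the Weyl chamber. The reason is \cite[Lemma 4.3]{VP}. The gaps between the singular numbers mark out a partial flag, and the next step is decided by the position of one fresh random vector relative to it.

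The same thing happens in interpolation. Let $b_1,\ldots,b_N$ be a reduced basis of a module $\cM\subset\F[X]^N$, with degrees $\la_1\ge\ldots\ge\la_N$. Impose one condition $\phi=0$, where $\phi$ is a nonzero functional on $\cM/(X-\alpha)\cM$, and let $i$ be the last index with $\phi(b_i)\neq0$. K\"otter's update \cite{Kot} subtracts multiples of $b_i$ from the earlier vectors and then multiplies $b_i$ by $X-\alpha$. Thus $\la_i$ increases by $1$ and the degrees are sorted again. For uniform $\phi$, the index $i$ has probability proportional to $t^{N-i}$ with $t=1/q$. This is the jump chain of the reflected walk, with its rates in the opposite order.

We use a richer signature $\la$, obtained by interpolating repeatedly modulo the equations already found. Its steps are far from uniform and we do not claim that it is Markov, but both parts of the mechanism survive.
\begin{enumerate}
\item[(i)] The steps are bounded, and the subspace attached to a gap of $\la$ stays fixed while the walk is away from the corresponding wall (Proposition \ref{prop:walk}).
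\item[(ii)] Only boundedly many values of the next symbol are in special position relative to such a subspace. We call these values \emph{heavy} (Proposition \ref{prop:heavy}).
\end{enumerate}
A nearby codeword forces $\la_1$ to be large, and this is possible only if linearly many received symbols are heavy. By (i) and (ii), very few of these symbols are random errors. The decoder collects them and repeats. It never solves a differential equation, which is why the characteristic plays no role.

\begin{rmk}
Several other ingredients come from elsewhere. The use of untransmitted derivatives through the Taylor identity \eqref{eq:taylor}, with monomials weighted by the order of differentiation, is the idea of \cite{BCPZZ}. The change of variables in Section \ref{sec:decoder} is that of Wu \cite{Wu}. That a random symbol is generic with respect to the others is already used in \cite{CS}, and the counting in Lemma \ref{lem:few} is a compression argument in the spirit of Littlestone--Warmuth \cite{LW}. What we add is the use of (i) and (ii) to sift out errors, together with an interpolation count which holds modulo an arbitrary ideal.
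\end{rmk}

\subsection{Worst-case errors in small characteristic?}
We do not give a list decoder for worst-case errors. Such a decoder could not be as fast as the one above. Indeed, take $n=q$ a power of $2$ and fix $a\geq 1$. The subspace polynomials of the additive subgroups of index $2^a$ give $\Omega(n^a)$ polynomials of degree at most $n/2^{a+1}$, each agreeing with $X^{n/2^a}$ at $n/2^a$ points; see Ben-Sasson--Kopparty--Radhakrishnan \cite{BKR}.

Two other limitations should be kept in mind. Our constants depend very badly on $\eps$, so the algorithm is not practical. Also, the adversary in Definition \ref{def:noise} does not see the random symbols.

\subsection{Notation}
Fix $\eps$ and set $\gamma=\eps/4$. Implied constants may depend on $\eps$, except in exponents of logarithms. Let $K=\F(X)$ and $\PP=\F\cup\{\infty\}$. For $\alpha\in\F$, let $\cO_\alpha\subset K$ be the ring of functions with no pole at $\alpha$. When $\alpha$ is understood we write $T=X-\alpha$.

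\subsection{Outline}
Section \ref{sec:prelim} recalls facts about polynomial matrices and fixes the constants. Section \ref{sec:signature} constructs the signature and proves (i), and Section \ref{sec:heavy} proves (ii). Section \ref{sec:decoder} defines the decoder and proves Theorem \ref{thm:main}.

\section{Polynomial matrix preliminaries}\label{sec:prelim}

For a \emph{shift} $\sigma\in\Z_{\ge0}^N$ and $v\in\F[X]^N$, let $\deg_\sigma v=\max_i(\deg v_i+\sigma_i)$. The next two results are standard; for the first see \cite{MS}.

\begin{prop}\label{prop:reduced}
Every submodule of $\F[X]^N$ of rank $N$ has a basis $b_1,\ldots,b_N$, called \emph{reduced}, such that for all $u_1,\ldots,u_N\in\F[X]$,
\[
\deg_\sigma\sum_i u_ib_i=\max_i\,(\deg u_i+\deg_\sigma b_i).
\]
Such a basis satisfies $\sum_i\deg_\sigma b_i=\deg\det(b_1,\ldots,b_N)+\sum_i\sigma_i$.
\end{prop}

\begin{prop}[Smith normal form]\label{prop:smith}
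Let $\cN$ be a submodule of $\cO_\alpha^N$ containing $T^s\cO_\alpha^N$. There are a basis $v_1,\ldots,v_N$ of $\cO_\alpha^N$ and integers $s\ge\mu_1\ge\ldots\ge\mu_N\ge0$, the \emph{singular numbers} of $\cN$, such that $\cN=\bigoplus_i T^{\mu_i}\cO_\alpha v_i$. In particular, $\cN$ has codimension $\sum_i\mu_i$ over $\F$, and its image in $(\F[T]/T^s)^N$ is the kernel of a square matrix.
\end{prop}

We use the following fast algorithms as black boxes.

\begin{prop}\label{prop:fast}
Consider polynomials, and polynomial matrices of bounded size, with degrees and shifts at most $d$. Each of the following can be done deterministically with $d(\log d)^{O(1)}$ field operations:
\begin{enumerate}
\item[(a)] multiplication, division, simultaneous reduction modulo pairwise coprime polynomials of total degree at most $d$, and Chinese remaindering for such moduli \cite{vzGG};
\item[(b)] finding an $\F[X]$-basis, with entries of degree $O(d)$, of the kernel of a matrix \cite{ZLS};
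\item[(c)] converting a basis of a module of full rank into a reduced basis \cite{Ale,GSSV}.
\end{enumerate}
\end{prop}

The Hasse derivatives $u^{[j]}$ of $u\in\F[X]$ are defined by $u(X+H)=\sum_j u^{[j]}(X)H^j$. They satisfy $\deg u^{[j]}\le\deg u$. Setting $H=\alpha-X$ gives, in every characteristic and for every $s\ge1$,
\begin{equation}\label{eq:taylor}
\sum_{j=0}^{s-1}(\alpha-X)^j\,u^{[j]}(X)\equiv u(\alpha)\pmod{(X-\alpha)^s}.
\end{equation}

We work with variables $Y_0,\ldots,Y_{s-1}$ and $Z_0,\ldots,Z_{s-1}$, which stand for the derivatives of a numerator and a denominator. Given positive integers $\omega$ and $x_0$, give $Y_j$ and $Z_j$ the \emph{weight} $\omega+j$, and extend the weight $\wt$ additively to monomials. Call a monomial \emph{small} if its weight is at most $x_0$, its total degree in the $Y_j$ is at most $(1+\gamma)s$, and its total degree in the $Z_j$ is at most $(1+\gamma)s$.

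\begin{lemma}\label{lem:constants}
There are positive integers $M,s,\omega,x_0$ and a number $\rho\in(0,1)$, depending only on $\gamma$, with the following properties. First,
\begin{equation}\label{eq:constants}
2\rho^{-\Delta}\le\gamma M,\qquad\text{where }\Delta:=M\omega+s .
\end{equation}
Second, a monomial drawn with probability proportional to $\rho^{\wt}$ is small with probability at least $1/2$.
\end{lemma}

\begin{proof}
Choose an integer $b$ so large that $M:=\lceil 2e^{b+1}/\gamma\rceil$ satisfies $\log(M+1)\le(1+\gamma/2)b$. Let $s$ be a multiple of $bM$, and set $\omega=s/(bM)$ and $\rho=e^{-b/s}$. Then $\rho^{-\Delta}=e^{b+1}$, which gives \eqref{eq:constants}.

The exponents in the random monomial are independent and geometric. The exponent of $Y_j$ has mean $\mu_j=(e^{1/M+bj/s}-1)^{-1}\le M$ and variance $\mu_j(1+\mu_j)\le(M+1)\mu_j$. Comparing the terms with $j\geq 1$ to an integral,
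\[
\sum_j\mu_j\le M+\frac sb\int_{1/M}^\infty\frac{dx}{e^x-1}\le M+\frac sb\log(M+1)\le M+(1+\gamma/2)s .
\]
Hence the degree in the $Y_j$ has variance $O(s)$, and by Chebyshev's inequality it exceeds $(1+\gamma)s$ with probability $O(1/s)$. The same holds for the $Z_j$. Fix $s$ so that each of these probabilities is at most $1/6$. Then fix $x_0$ so that the weight exceeds $x_0$ with probability at most $1/6$.
\end{proof}

These constants are fixed from now on. Let $V_x\subset K[Y,Z]$ be the $K$-span of the monomials of weight at most $x$, and let $L_x$ be their $\cO_\alpha$-span. Set
\[
V=V_{x_0+\Delta},\qquad N=\dim_K V .
\]
The number $N$ depends only on $\eps$.

\section{The signature of a set of points}\label{sec:signature}

A \emph{point} is a pair $(\alpha,r)\in\F\times\PP$. A \emph{configuration} is a set of points with distinct first coordinates. We say that a pair of polynomials $(u,v)$ \emph{passes through} $(\alpha,r)$ if $(u(\alpha),v(\alpha))\neq(0,0)$ and $u(\alpha)/v(\alpha)=r$.

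Guided by \eqref{eq:taylor}, put $\hat Y=\sum_{j<s}(-T)^jY_j$ and $\hat Z=\sum_{j<s}(-T)^jZ_j$, and define
\[
(\ell_r,\nu_r)=\begin{cases}(\hat Y-r\hat Z,\ \hat Z)& r\in\F,\\ (\hat Z,\ \hat Y)& r=\infty.\end{cases}
\]
Directly from this definition,
\begin{equation}\label{eq:forms}
\ell_{r'}\text{ is congruent modulo }\ell_r\text{ to a nonzero scalar multiple of }\nu_r\qquad(r'\neq r).
\end{equation}
Let $\fa_{\alpha,r}$ be the ideal of $\cO_\alpha[Y,Z]$ generated by $\ell_r$ and $T^s$. For a $K$-subspace $I\subset V$, set
\begin{equation}\label{eq:local}
\cN_{\alpha,r}(I)=\{Q\in L_{x_0}:\ \nu_r^{M-1}Q\in I+\fa_{\alpha,r}\},
\end{equation}
the sum being taken in $K[Y,Z]$. This is an $\cO_\alpha$-module which contains $T^sL_{x_0}$ and increases with $I$. Its elements vanish to order $s$ at the point, modulo the equations in $I$.

Fix a pair $\kappa=(\kappa_1,\kappa_2)$ of nonnegative integers, which we usually omit from the notation. For $Q\in\F[X][Y,Z]$, let $\deg_\kappa Q$ be the degree of $Q$ when $X$ has degree $1$, each $Y_j$ has degree $\kappa_1$, and each $Z_j$ has degree $\kappa_2$.

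\begin{defi}\label{def:closed}
Let $S$ be a configuration and $D\in\Z$. A $K$-subspace $I\subset V$ is \emph{$(S,D)$-closed} if the following hold.
\begin{enumerate}
\item[(C1)] If $Q\in I$, and the product of $Q$ with one of the variables lies in $V$, then this product lies in $I$.
\item[(C2)] If $Q\in V_{x_0}$ has coefficients in $\F[X]$, satisfies $\deg_\kappa Q\le D$, and lies in $\cN_{\alpha,r}(I)$ for all $(\alpha,r)\in S$, then $Q\in I$.
\end{enumerate}
The space $V$ is closed. Intersections of closed spaces are closed, because \eqref{eq:local} increases with $I$. We write $I(S,D)$ for the smallest $(S,D)$-closed subspace.
\end{defi}

The spaces $I(S,D)$ increase with $D$, and they are zero for $D<0$. For $D\ge s|S|$ they contain the scalar $\prod_{(\alpha,r)\in S}(X-\alpha)^s$, hence $1$, and so by (C1) they equal $V$.

\begin{defi}\label{def:signature}
The \emph{signature} of $S$ is the tuple $s|S|\ge\la_1(S)\ge\ldots\ge\la_N(S)\ge0$ determined by
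\[
\dim V/I(S,D)=\#\{j:\la_j(S)>D\}\qquad\text{for all }D\in\Z .
\]
Set $\la_{N+1}(S)=-\infty$. If $1\le j\le N$ and $\la_j(S)>\la_{j+1}(S)$, let $I_j(S)=I(S,\la_j(S)-1)$. This space has codimension $j$, and these spaces form a partial flag in $V$.
\end{defi}

As points are added, the signature walks in the Weyl chamber. The next result is part (i) of the mechanism.

\begin{prop}\label{prop:walk}
Let $S_0\subset S$ be configurations with $|S\setminus S_0|\le m$. Then for all $1\le j\le N$,
\[
\la_j(S_0)\le\la_j(S)\le\la_j(S_0)+sm .
\]
If moreover $\la_j(S)-\la_{j+1}(S)>sm$, then $I_j(S_0)$ is defined and equals $I_j(S)$.
\end{prop}

\begin{proof}
We claim that for every $D$,
\begin{equation}\label{eq:sandwich}
I(S,D)\subset I(S_0,D)\subset I(S,D+sm).
\end{equation}
The first inclusion holds because every $(S_0,D)$-closed space is $(S,D)$-closed.

For the second, we check that $I=I(S,D+sm)$ is $(S_0,D)$-closed. Let $Q$ satisfy the hypotheses of (C2) for $(S_0,D)$, and let $G=\prod_{(\alpha,r)\in S\setminus S_0}(X-\alpha)^s$. Then $\deg_\kappa(GQ)\le D+sm$. The polynomial $GQ$ lies in $\cN_{\alpha,r}(I)$ at the points of $S_0$ because $Q$ does, and at the remaining points because it is divisible by $T^s$. Hence $GQ\in I$, and so $Q\in I$ as $G\in K^\times$.

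Taking dimensions in \eqref{eq:sandwich} gives the first assertion. The second is trivial for $j=N$, where both spaces are zero. For $j<N$, take $D=\la_{j+1}(S)$. Both outer terms in \eqref{eq:sandwich} then equal $I_j(S)$. So $I(S_0,D)=I_j(S)$ has codimension $j$, which means that it is $I_j(S_0)$.
\end{proof}

Next we show that a curve through many points of $S$ pushes up the first coordinate of the signature.

\begin{prop}\label{prop:planted}
Suppose that $\deg u\le\kappa_1$, $\deg v\le\kappa_2$, and $(u,v)$ passes through at least $a$ points of $S$. Then $\la_1(S)\ge sa$.
\end{prop}

\begin{proof}
Let $\ev:K[Y,Z]\to K$ be the substitution $Y_j\mapsto u^{[j]}$, $Z_j\mapsto v^{[j]}$, and let $I=V\cap\ker\ev$. Since $1\notin I$, it suffices to show that $I$ is $(S,sa-1)$-closed. Condition (C1) is clear.

Let $Q$ satisfy the hypotheses of (C2), so that $\ev(Q)$ is a polynomial of degree less than $sa$. Suppose $(u,v)$ passes through $(\alpha,r)\in S$. By \eqref{eq:taylor}, $\ev(\ell_r)\in T^s\cO_\alpha$ and $\ev(\nu_r)$ is a unit of $\cO_\alpha$. Applying $\ev$ to the relation $\nu_r^{M-1}Q\in I+\fa_{\alpha,r}$ gives $\ev(Q)\in T^s\cO_\alpha$. Thus $\ev(Q)$ has at least $sa$ zeros counted with multiplicity, so it vanishes.
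\end{proof}

\section{Heavy values}\label{sec:heavy}

This section proves part (ii) of the mechanism, together with the fact that a high coordinate of the signature requires many steps in special position.

\begin{prop}\label{prop:heavy}
To each proper subspace $I\subset V$ satisfying \textup{(C1)} and each $\alpha\in\F$, one can attach a set $\mathcal H(I,\alpha)\subset\PP$, depending only on $I$ and $\alpha$, such that the following hold.
\begin{enumerate}
\item[(a)] $|\mathcal H(I,\alpha)|<M$.
\item[(b)] Suppose that $|S|\le n$, that $\kappa_1+\kappa_2\le n$, and that $I$ is $(S,D)$-closed for some $D\ge s(\kappa_1+\kappa_2+3\gamma n)$. Then more than $\gamma n$ points $(\alpha,r)\in S$ satisfy $r\in\mathcal H(I,\alpha)$.
\end{enumerate}
\end{prop}

Fix such a subspace $I$. Order the monomials by weight, breaking ties lexicographically. This order is preserved under multiplication by a monomial. Let $\Sigma$ be the set of monomials of $V$ which are not the leading monomial of any element of $I$. The span of $\Sigma$ meets $I$ trivially, and for $y\le x_0+\Delta$ we have
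\begin{equation}\label{eq:hilbert}
h(y):=\#\{\mu\in\Sigma:\wt\mu\le y\}=\dim_K V_y/(I\cap V_y).
\end{equation}
We use the first expression to define $h(y)$ for all $y\geq 0$. Let $B_x$ be the set of small monomials in $\Sigma$ of weight at most $x$.

We need two lemmas. The first finds a scale at which $h$ grows slowly, whatever $I$ may be.

\begin{lemma}\label{lem:scale}
There is an integer $0\le x\le x_0$ such that $B_x\neq\emptyset$ and $h(x+\Delta)\le\gamma M|B_x|$.
\end{lemma}

\begin{proof}
Suppose $Q\in I$ has leading monomial $\mu$, and $\xi$ is a variable with $\xi\mu\in V$. Every monomial of $Q$ has weight at most $\wt\mu$, so $\xi Q\in V$. By (C1), $\xi\mu$ is then the leading monomial of an element of $I$. It follows that $\Sigma$ is closed under taking divisors. It is nonempty because $I\neq V$, so $1\in B_x$ for all $x\ge0$.

Consider the random monomial of Lemma \ref{lem:constants}. The event that it lies in $\Sigma$ and the event that it is small are both decreasing in its exponents, which are independent. Harris's inequality \cite{Har} states that two such events are nonnegatively correlated. Hence
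\[
\sum_{\mu\in\Sigma\text{ small}}\rho^{\wt\mu}\ \ge\ \frac12\sum_{\mu\in\Sigma}\rho^{\wt\mu}.
\]
Dividing by $1-\rho$ gives
\[
\sum_{x\ge0}\rho^x|B_x|\ \ge\ \frac12\sum_{x\ge0}\rho^xh(x)\ \ge\ \frac{\rho^\Delta}{2}\sum_{x\ge0}\rho^xh(x+\Delta).
\]
So some $x\ge0$ satisfies $h(x+\Delta)\le2\rho^{-\Delta}|B_x|$, which is at most $\gamma M|B_x|$ by \eqref{eq:constants}. If $x>x_0$ we may replace it by $x_0$, since $B_x=B_{x_0}$ and $h$ is nondecreasing.
\end{proof}

\begin{defi}\label{def:heavy}
Let $x$ be the least integer as in Lemma \ref{lem:scale}, let $B=B_x$, and let $U\subset L_{x}$ be the $\cO_\alpha$-span of $B$. The \emph{cost} of a point is
\[
\operatorname{cost}(\alpha,r)=\dim_\F U/(U\cap\cN_{\alpha,r}(I)).
\]
This is the sum of the singular numbers of $U\cap\cN_{\alpha,r}(I)$ in $U$, so it is at most $s|B|$. The set of \emph{heavy values} is
\[
\mathcal H(I,\alpha)=\{r\in\PP:\ \operatorname{cost}(\alpha,r)>\gamma s|B|\}.
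\]
\end{defi}

The second lemma says that the different values over one $\alpha$ share a common budget.

\begin{lemma}\label{lem:budget}
For distinct $r_1,\ldots,r_M\in\PP$,
\[
\sum_{i=1}^M\operatorname{cost}(\alpha,r_i)\le s\,h(x+\Delta).
\]
\end{lemma}

\begin{proof}
Consider the natural map of $\cO_\alpha$-modules
\[
\varphi:L_{x+\Delta}\longrightarrow\bigoplus_{i=1}^M K[Y,Z]/(I+\fa_{\alpha,r_i}).
\]
Its kernel contains $I\cap L_{x+\Delta}$ and $T^sL_{x+\Delta}$. The module $L_{x+\Delta}/(I\cap L_{x+\Delta})$ is finitely generated and torsion-free, hence free. Its rank is $h(x+\Delta)$ by \eqref{eq:hilbert}. Therefore
\begin{equation}\label{eq:image}
\dim_\F\operatorname{im}\varphi\le s\,h(x+\Delta).
\end{equation}

Fix $i$. Each term of $\prod_{i'\neq i}\ell_{r_{i'}}$ is, for some $j\geq 0$, a scalar times $T^j$ times a monomial of weight $(M-1)\omega+j$. Let $P_i$ be the sum of the terms with $j<s$. Then $P_i\in L_\Delta$, so $P_iQ\in L_{x+\Delta}$ for every $Q\in U$.

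For $i'\ne i$ we have $P_i\in\fa_{\alpha,r_{i'}}$, so component $i'$ of $\varphi(P_iQ)$ is zero. By \eqref{eq:forms}, component $i$ is a fixed nonzero scalar times the class of $\nu_{r_i}^{M-1}Q$. This class vanishes exactly when $Q\in\cN_{\alpha,r_i}(I)$. So for each $i$, the image of $\varphi$ contains a subspace of the $i$th summand of dimension $\operatorname{cost}(\alpha,r_i)$. Now apply \eqref{eq:image}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:heavy}]
By Lemmas \ref{lem:scale} and \ref{lem:budget}, any $M$ distinct values have total cost at most $M\gamma s|B|$. They cannot all be heavy, which proves (a).

For (b), let $\mathcal Q$ be the space of linear combinations of $B$ whose coefficients are polynomials of degree at most $2\gamma sn$. Then $\dim_\F\mathcal Q>2\gamma sn|B|$. The monomials of $B$ are small, so each $Q\in\mathcal Q$ lies in $V_{x_0}$ and satisfies
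\[
\deg_\kappa Q\le2\gamma sn+(1+\gamma)s(\kappa_1+\kappa_2)\le D .
\]
Suppose that at most $\gamma n$ points of $S$ are heavy. The requirement $Q\in\cN_{\alpha,r}(I)$ imposes at most $\operatorname{cost}(\alpha,r)$ linear conditions on $\mathcal Q$, and
\[
\sum_{(\alpha,r)\in S}\operatorname{cost}(\alpha,r)\le\gamma n\cdot s|B|+n\cdot\gamma s|B|<\dim_\F\mathcal Q .
\]
So some nonzero $Q\in\mathcal Q$ satisfies all of these conditions, and (C2) gives $Q\in I$. This is impossible, since $Q$ lies in the span of $\Sigma$.
\end{proof}

\section{Sifting out the random errors}\label{sec:decoder}

In this section we prove Theorem \ref{thm:main}. Assume $n\ge(N+3)/\gamma$, and set
\[
m=\left\lfloor\frac{\gamma n}{N+3}\right\rfloor,\qquad c=\frac{\gamma}{2(N+3)},
\]
so that $m\ge cn$ and $m\ge1$. For $A\subset\{1,\ldots,n\}$, let
\[
\cM_A=\{(\Psi,\Lambda)\in\F[X]^2:\ \Psi(\alpha_i)=w_i\Lambda(\alpha_i)\text{ for all }i\in A\}.
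\]
This module has the basis $(G_A,0),(R_A,1)$, where $G_A=\prod_{i\in A}(X-\alpha_i)$ and $R_A$ is the interpolant of $w$ on $A$ of degree less than $|A|$. Every basis therefore has determinant a nonzero scalar multiple of $G_A$. In particular, it evaluates to a basis of $\F^2$ at each $\alpha_i$ with $i\notin A$.

\begin{defi}[The decoder]\label{def:decoder}
Start with $A=\emptyset$ and repeat the following \emph{round}.
\begin{enumerate}
\item Using only the symbols in $A$, compute a reduced basis $b_1,b_2$ of $\cM_A$ for the shift $(0,k-1)$, with shifted degrees $d_1\le d_2$. For each $i\notin A$, write
\[
(w_i,1)=y_i\,b_1(\alpha_i)+z_i\,b_2(\alpha_i)
\]
and set $r_i=y_i/z_i\in\PP$. Let $S=\{(\alpha_i,r_i):i\notin A\}$.
\item For each \emph{guess} $g\in\{0,m,2m,\ldots,\lceil n/m\rceil m\}$ with $g+k-1\ge d_2$, compute the signature of $S$ for
\[
\kappa=(g+k-1-d_1,\ g+k-1-d_2).
\]
Let $j\le N$ be the least index with $\la_j(S)-\la_{j+1}(S)>sm$, and let
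\[
P_g=\{i\notin A:\ r_i\in\mathcal H(I_j(S),\alpha_i)\}.
\]
\item If some $P_g$ has more than $\gamma n$ elements, add the first such set to $A$ and begin a new round. Otherwise stop and output the first coordinate of $b_1$ divided by the second. Report failure if this is not a polynomial of degree less than $k$.
\end{enumerate}
\end{defi}

The set $A$ is enlarged fewer than $1/\gamma$ times. Let $A_*$ be its final value. We show first that the decoder is correct unless it collects many random errors, and then that this is unlikely.

\begin{lemma}\label{lem:correct}
Assume \eqref{eq:budget}. If $|A_*\cap\Er|\le m$, then the decoder outputs $f$.
\end{lemma}

\begin{proof}
Consider the last round, so that $A=A_*$. Let $\Lambda$ be the product of $X-\alpha_i$ over those $i\in A$ with $w_i\neq f(\alpha_i)$, and let $e_A=\deg\Lambda$. By hypothesis $e_A\le|\Ea|+m$. The vector $(\Lambda f,\Lambda)$ lies in $\cM_A$ and has shifted degree $e_A+k-1$. Write
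\begin{equation}\label{eq:uv}
(\Lambda f,\Lambda)=ub_1+vb_2,\qquad u,v\in\F[X].
\end{equation}
Let $g$ be the multiple of $m$ with $e_A\le g<e_A+m$, and define $\kappa$ by the formula in step 2. Proposition \ref{prop:reduced} gives $\deg u\le\kappa_1$ and $\deg v\le\kappa_2$. If $\kappa_2<0$, then $v=0$, and \eqref{eq:uv} shows that the output is $f$.

Suppose instead that $\kappa_2\ge0$, so that the guess $g$ is tried. We show that the decoder would not have stopped. Since $d_1+d_2=|A|+k-1$,
\[
\kappa_1+\kappa_2=2g+k-1-|A|\le2e_A+2m+k-|A| .
\]
Let $a$ be the number of $i\notin A$ with $w_i=f(\alpha_i)$. For each such $i$, evaluating \eqref{eq:uv} gives $(u(\alpha_i),v(\alpha_i))=\Lambda(\alpha_i)(y_i,z_i)$ with $\Lambda(\alpha_i)\neq0$. Thus $(u,v)$ passes through at least $a$ points of $S$.

By \eqref{eq:budget}, the word has at least $k+|\Ea|+4\gamma n$ correct symbols, and $|A|-e_A$ of them are in $A$. Hence
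\[
a\ge k+2e_A-m+4\gamma n-|A|\ge\kappa_1+\kappa_2+4\gamma n-3m .
\]
In particular $\kappa_1+\kappa_2\le a\le n$. By Proposition \ref{prop:planted} and the minimality of $j$,
\[
\la_j(S)-1\ \ge\ sa-(N-1)sm-1\ \ge\ s\bigl(\kappa_1+\kappa_2+4\gamma n-(N+3)m\bigr)\ \ge\ s(\kappa_1+\kappa_2+3\gamma n).
\]
The space $I_j(S)$ is proper and $(S,\la_j(S)-1)$-closed. Proposition \ref{prop:heavy}(b) now gives $|P_g|>\gamma n$, contradicting the fact that this round is the last.
\end{proof}

The subspaces used by the decoder depend on the very symbols being tested. Proposition \ref{prop:walk} removes this difficulty. Any $m$ symbols may be regarded as the last $m$ steps of the walk, and the subspace at a long gap is settled before those steps are taken.

\begin{lemma}\label{lem:few}
There is a constant $C$, depending only on $\eps$, such that
\[
\Pr(|A_*\cap\Er|\ge m)\le(C\delta)^m .
\]
\end{lemma}

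\begin{proof}
Fix an ordering of $\PP$. On the event in question, choose $W\subset A_*\cap\Er$ with $|W|=m$, and form a \emph{record} consisting of:
\begin{itemize}
\item the set $W$;
\item the sequence of pairs $(g,j)$ which were used to enlarge $A$;
\item for each $i\in W$, the round in which $i$ was added to $A$, and the position of $r_i$ in the list $\mathcal H(I_j(S),\alpha_i)$ used in that round.
\end{itemize}
There are at most $1/c+2$ guesses, so the second item has $O(1)$ possibilities. By Proposition \ref{prop:heavy}(a), the number of possible records is at most
\[
O(1)\binom nm\Bigl(\frac M\gamma\Bigr)^m\le O(1)\Bigl(\frac{eM}{c\gamma}\Bigr)^m\le C^m .
\]

We claim that the record and the symbols $(w_i)_{i\notin W}$ determine $(w_i)_{i\in W}$. To see this, replay the rounds in which $A$ was enlarged. Assume inductively that $A$ and the symbols on $A$ are known at the start of a round. These determine $b_1$ and $b_2$, and together with the record they determine $\kappa$ and $j$. They also give us
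\[
S_0=\{(\alpha_i,r_i):i\notin A\cup W\}.
\]
Since $|S\setminus S_0|\le m$ and $\la_j(S)-\la_{j+1}(S)>sm$, Proposition \ref{prop:walk} gives $I_j(S)=I_j(S_0)$. So this space and all its lists of heavy values are known.

We can now test which indices outside $W$ are added to $A$. The record tells us which indices $i\in W$ are added, and identifies $r_i$ for each of them. Finally, $r_i$ determines $w_i$, since $b_1(\alpha_i),b_2(\alpha_i)$ is a basis of $\F^2$. This completes the induction. Every element of $W$ is added in some round, so the claim follows.

Now fix a record. For it to occur, $(w_i)_{i\in W}$ must equal a prescribed function of $(w_i)_{i\notin W}$. By Definition \ref{def:noise} this has probability at most $\delta^m$. A union bound over records finishes the proof.
\end{proof}

\begin{lemma}\label{lem:time}
The decoder can be run with $n(\log n)^{O(1)}$ field operations.
\end{lemma}

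\begin{proof}
There are $O(1)$ rounds and guesses, and steps 1 and 3 are covered by Proposition \ref{prop:fast}. The signature is found by binary search from $O(\log n)$ of the spaces $I(S,D)$ with $D\le sn$. So it suffices to compute one such space, and to test all points of $S$ for heaviness, within the stated time. We store a subspace $I\subset V$ by $O(1)$ spanning vectors in $\F[X]^N$ of degree $O(n)$.

\emph{The local conditions.} By Proposition \ref{prop:fast}(b), find a matrix $\Pi$ whose rows are a basis of the module of polynomial row vectors annihilating $I$. This module is saturated, hence a direct summand of $\F[X]^N$. So $\Pi$ has kernel $I$ on $V$, and maps $L:=L_{x_0+\Delta}$ onto $\cO_\alpha^{N-\dim I}$ for every $\alpha$. Reduce $\Pi$ modulo $(X-\alpha)^s$ for all points of $S$ simultaneously.

Fix a point, and let $\tilde\nu\in L_\Delta$ be $\nu_r^{M-1}$ with its terms divisible by $T^s$ removed. For $Q\in L_{x_0}$,
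\[
Q\in\cN_{\alpha,r}(I)\iff\Pi(\tilde\nu Q)\in\Pi(\fa_{\alpha,r}\cap L).
\]
The module on the right contains $T^s\cO_\alpha^{N-\dim I}$, so the condition can be read modulo $T^s$. Membership in $\fa_{\alpha,r}$ is tested by using $\ell_r=0$ to eliminate $Y_0$ or $Z_0$, and then reducing modulo $T^s$. Thus the image of $\cN_{\alpha,r}(I)$ modulo $T^s$ is found by linear algebra of bounded size over $\F$. This takes $O(1)$ operations per point.

\emph{Applying \textup{(C2)}.} By Proposition \ref{prop:smith}, each of these images is the kernel of a square matrix over $\F[T]/T^s$. Chinese remaindering combines these into one matrix $\Gamma$ modulo $G=\prod_{(\alpha,r)\in S}(X-\alpha)^s$. The polynomial vectors satisfying all the local conditions form the module
\[
\{Q:\ \Gamma Q\equiv0\pmod G\}.
\]
We obtain a basis of it by projecting a basis of the kernel of $(\Gamma\mid G\cdot\mathrm{Id})$. We then reduce this basis for the shift given by $\deg_\kappa$, whose entries are $O(n)$. By Proposition \ref{prop:reduced}, the basis vectors with $\deg_\kappa\le D$ span the same $K$-space as all the vectors satisfying the hypotheses of (C2).

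\emph{Computing $I(S,D)$.} The vectors required by (C1) are found by intersecting $I$ with a coordinate subspace for each variable, which is a kernel computation. Start from $I=0$, and keep adding the vectors required by (C1) and (C2). All added vectors lie in $I(S,D)$, and the dimension can increase at most $N$ times. So we reach $I(S,D)$ in $O(1)$ steps, and the degrees remain $O(n)$ throughout.

\emph{Testing heaviness.} The set $\Sigma$, and hence $B$, is determined by the dimensions of the intersections of $I$ with $N$ coordinate subspaces. Given $B$ and the local conditions, each cost takes $O(1)$ operations to compute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:correct} and \ref{lem:few}, the decoder fails to output $f$ with probability at most $(C\delta)^m$. If $C\delta\le1$ this is at most $(C\delta)^{cn}$, and otherwise the probability bound is trivial. Lemma \ref{lem:time} gives the running time. Enlarging $C$ if necessary completes the proof.
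\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:capacity}]
Let $\Er$ be the set of altered positions and let $\Ea=\emptyset$. By Hoeffding's inequality, $|\Er|\le(\theta+\eps)n\le n-k-\eps n$ except with probability at most $e^{-2\eps^2n}$. Conditionally on $\Er$, the received word is a $\delta$-corruption with $\delta=1/(q-1)\le1/(n-1)$. Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
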